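\documentclass[a4paper,10pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Con}{\mathcal{C}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newenvironment{pr}{\begin{proof}[\textbf{Proof:}]}{\end{proof}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{The timelike geodesic flow for weak solutions of the Einstein equations}
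\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a continuous Lorentzian metric with locally square-integrable Christoffel symbols has a unique timelike geodesic flow, defined almost everywhere, as soon as its distributional Ricci curvature is a measure. This covers all vacuum solutions of this regularity and all such metrics satisfying the strong or the weak energy condition. The flow preserves the Liouville measure. It is the limit of the geodesic flows of every sequence of smooth metrics that converges locally uniformly to the given one and is bounded in $W^{1,2}_\loc$. For Lipschitz metrics with bounded Ricci curvature there are no exceptional initial data, and maximal timelike curves do not branch. Furthermore, we obtain a criterion, in terms of tidal forces alone, for a vacuum spacetime to have no extension of class $\Con^0\cap W^{1,p}_\loc$, $p>2$.
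\end{abstract}

\section{Introduction}
Timelike geodesics are the world lines of freely falling observers, and much of general relativity is phrased in terms of them. Their incompleteness signals a singularity (\cite[Chapter 8]{HE:73}), collisionless matter is transported along them, and their relative acceleration measures the gravitational field.

For a metric of class $\Con^{1,1}$ one has the following four basic facts.
\begin{enumerate}
 \item A geodesic exists for every initial velocity and is determined by it.
 \item The geodesic flow preserves the Liouville measure.
 \item Geodesics depend continuously on the metric.
 \item Maximal timelike curves are geodesics, and so they do not branch.
\end{enumerate}
Uniqueness fails already for metrics in $\Con^{1,\alpha}$ with $\alpha<1$ (\cite{HW:51}).

The Einstein equations, on the other hand, make sense for much rougher metrics. If $g$ is continuous and its Christoffel symbols are locally square-integrable, then its curvature is a well-defined distribution (\cite{GT:87}). This is the standard class of weak solutions, and the class in which Christodoulou formulated strong cosmic censorship (\cite{Chr:09}). It contains thin shells, impulsive gravitational waves and the rough vacuum solutions of Luk and Rodnianski (\cite{LR:17}). The coefficients of the geodesic equation are then merely in $L^2_\loc$, and the full curvature tensor of a vacuum solution need not even be a measure. So it is not clear that a weak solution predicts the motion of test particles at all.
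\bigskip

Geodesics of rough metrics have been approached from several directions. For continuous metrics, Chru\'sciel and Grant (\cite{CG:12}) introduced limit geodesics, which are defined through smooth approximations and may depend on them. S\"amann (\cite{Sae:16}) extended the theory of global hyperbolicity to continuous metrics. Pointing out that no intrinsic notion of geodesic is available there, he constructed maximal curves instead.

For Lipschitz metrics the geodesic equation has solutions in the sense of Filippov (\cite{Ste:14}), and maximal curves are among them (\cite{LLS:21}, see also \cite{GrL:18}). Uniqueness has been verified for explicit impulsive waves (e.g.\ \cite{PSSS:15}). In general, the absence of branching is imposed as a hypothesis, for instance in \cite{KOSS:22} and in the synthetic theory of \cite{CM:24}.

Reintjes and Temple (\cite{RT:24}, see also \cite{KRSV:26}) construct geodesics of unbounded connections by changing coordinates. They need the full Riemann tensor to be in $L^p$, with $p$ larger than the dimension.

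The theory of DiPerna and Lions (\cite{DL:89a}) and Ambrosio (\cite{Amb:04}) gives flows that are defined almost everywhere. It applies to the geodesic equation if the Christoffel symbols have bounded variation, which is one derivative more than weak solutions have. Less is needed for Newton's equation: a bounded force in $H^{3/4}$ suffices (\cite{CJ:10}), and so does the Coulomb field of a measure (\cite{BBC:16}). Closest to the present work is the result of Jabin and Masmoudi (\cite{JM:15}), who constructed the flow of relativistic charged particles in a vacuum Maxwell field on Minkowski space that is only square-integrable.
\bigskip

We show that the Einstein equations make up for the missing derivative. If $g\in\Con^0\cap W^{1,2}_\loc$ and $\Ric$ is a measure, then the first three facts above hold for almost every timelike initial velocity (Theorem \ref{thm-flow}), and the fourth holds for families of curves of bounded density (Proposition \ref{prop-max}). Uniqueness is likewise understood among such families. No symmetry, gauge condition or bound on the Weyl curvature is assumed, and the hypothesis on $\Ric$ follows from the strong or the weak energy condition. For Lipschitz metrics with bounded Ricci curvature we get existence and uniqueness for \emph{every} timelike initial velocity (Theorem \ref{thm-lip}). To our knowledge these results are new even for vacuum metrics of class $\Con^1$.

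The reason behind them is the following. Freeze a timelike velocity $\xi$ and consider the force $V=\Gamma(\xi,\xi)$ as a vector field on spacetime. Up to derivatives in the direction $\xi$, it solves an \emph{elliptic} system whose source is a measure. Therefore $V$ is the sum of two parts. One is a derivative in the direction $\xi$ and can be integrated along the trajectory. The other is as regular as the Newtonian field of a finite mass. That slow particles do not resonate with waves is a familiar principle for the Vlasov--Maxwell system (\cite{BGP:04, JM:15}); the point here is to implement it for the quasilinear Einstein equations in arbitrary coordinates. We combine it with the logarithmic estimates of Crippa and De Lellis (\cite{CDL:08}), weighting positions and velocities differently as in \cite{BBC:16, Iac:22}, and with velocity averaging (\cite{GLPS:88, DL:89b}).
\bigskip

The article is organized as follows. After fixing notation, we decompose the force in Section \ref{sec-force}. In Section \ref{sec-cong} we use this to compare families of approximate geodesics, and in Section \ref{sec-flow} we construct the flow and prove its stability. Section \ref{sec-max} treats maximal curves and Lipschitz metrics. Finally, in Section \ref{sec-ext}, we derive the inextendibility criterion.

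\subsection*{Preliminaries}
Throughout, $M$ is a smooth connected manifold of dimension $n\geq2$ and $g$ is a Lorentzian metric of class $\Con^0\cap W^{1,2}_\loc$. We fix a smooth Riemannian metric $h$ on $M$, and one on $TM$ with distance $d$. The open set of all timelike vectors is denoted by $\T\subseteq TM$. In a chart we write $z=(x,\xi)$ for points of $TM$. The \emph{Liouville measure} is $\mu:=|\det g|\,dx\,d\xi$; for a smooth metric it is preserved by the geodesic flow. The letter $C$ stands for constants that may change from line to line.

The Christoffel symbols are in $L^2_\loc$, so
\begin{equation}\label{eq-ric}
 \Ric_{bc}=\p_a\Gamma^a_{bc}-\p_b\Gamma^a_{ac}+\Gamma^a_{ad}\Gamma^d_{bc}-\Gamma^a_{bd}\Gamma^d_{ac}
\end{equation}
belongs to $W^{-1,2}_\loc+L^1_\loc$. This space is a module over the algebra $\Con^0\cap W^{1,2}_\loc$, hence the Einstein tensor $\mathrm{Ein}$ is defined too. The \emph{strong energy condition} requires the distribution $\Ric(Y,Y)$ to be non-negative for all smooth timelike local vector fields $Y$. The \emph{weak energy condition}, which we consider only for $n\geq 3$, requires the same of $\mathrm{Ein}(Y,Y)$.

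\begin{defi}\label{def-adm}
\leavevmode
\begin{enumerate}
 \item The metric $g$ is \emph{admissible} if the components of $\Ric$ are locally finite signed measures.
 \item A sequence $(g_k)_k$ of smooth Lorentzian metrics \emph{approximates} $g$ if it converges to $g$ locally uniformly and is bounded in $W^{1,2}_\loc$.
\end{enumerate}
\end{defi}

Approximating sequences exist by mollification, and their Christoffel symbols $\Gamma_k$ converge to $\Gamma$ weakly in $L^2_\loc$. Clearly $g$ is admissible if $\Ric\in L^1_\loc$, in particular in vacuum.

\begin{lem}\label{lem-ec}
The metric $g$ is admissible if it satisfies the strong or the weak energy condition. It is also admissible if it is approximated by smooth metrics that satisfy one of these conditions.
\end{lem}
\begin{pr}
Near any point choose finitely many constant timelike vectors $\xi_i$ such that the $\xi_i\otimes\xi_i$ span the symmetric tensors. Non-negative distributions are measures, so $\Ric$, respectively $\mathrm{Ein}$, is a measure. In the second case use $\Ric=\mathrm{Ein}-\frac1{n-2}(\mathrm{tr}_g\mathrm{Ein})g$. The module product agrees here with the product of a measure and a continuous function, as one sees by mollifying the function.

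For an approximating sequence, \eqref{eq-ric} and an integration by parts show that the integrals of $\Ric[g_k]$ and $\mathrm{Ein}[g_k]$ against a fixed cut-off function are bounded. By the sign condition and the argument above, $\Ric[g_k]$ is bounded in $L^1_\loc$. So the part of \eqref{eq-ric} that is linear in $\Gamma_k$ is bounded in $L^1_\loc$, and its distributional limit is a measure.
\end{pr}

We fix a Borel representative of the tensor $\nabla^g-\nabla^h$. This defines the Christoffel symbols at every point, consistently in all charts. We set
\begin{equation*}
 V^a(x,\xi):=\Gamma^a_{bc}(x)\xi^b\xi^c,\qquad D:=\xi^a\p_{x^a},\qquad X:=D-V^a\p_{\xi^a}\,,
\end{equation*}
so that $X$ is the geodesic spray.

\begin{defi}
A \emph{geodesic} is a $\Con^1$-curve $\gamma$ such that $\dot\gamma$ is locally absolutely continuous and $\ddot\gamma=-V(\gamma,\dot\gamma)$ almost everywhere. It is \emph{timelike} if $\dot\gamma$ takes values in $\T$.
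\end{defi}

For a single curve this depends on the representative, but for the families considered below it does not.

\section{The gravitational force}\label{sec-force}
In this section we work in a chart and regard $\xi$ as a parameter. For an $\R^n$-valued function $u$ let $\curl u:=(\p_au^b-\p_bu^a)_{a<b}$, and set
\begin{equation*}
 \cL u:=(\dv u,\curl u),\qquad \cK u:=(0,\curl u)\,.
\end{equation*}
These operators have constant coefficients and $\cL^*\cL=-\Delta$, where $\Delta$ is the Euclidean Laplacian in all $n$ variables. We write $\eta$ for the Minkowski metric and $e_0,\ldots,e_{n-1}$ for the standard basis. The matrix
\begin{equation*}
 B_{ab}(x,\xi):=g_{ab}-2\delta^0_a\,g_{bc}\xi^c-\delta_{ab}
\end{equation*}
vanishes if $g=\eta$ and $\xi=e_0$.

\begin{lem}\label{lem-sys}
In the sense of distributions in $x$ we have
\begin{equation}\label{eq-sys}
 \cL V+\cK(BV)=Dw+\nu\,.
\end{equation}
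Here $w$ and $\nu-(\Ric(\xi,\xi),0)$ are polynomials in $\xi$, whose coefficients are locally bounded by $C|\p g|$ and $C|\p g|^2$, respectively.
\end{lem}
\begin{pr}
Contracting \eqref{eq-ric} with $\xi^b\xi^c$ gives
\begin{equation*}
 \dv V=D(\Gamma^a_{ac}\xi^c)+\Ric(\xi,\xi)+O(|\p g|^2)\,.
\end{equation*}
With $N:=g(\xi,\xi)$ we have $g_{ab}V^b=D(g_{ac}\xi^c)-\frac12\p_aN$, and hence $g(\xi,V)=\frac12DN$. Therefore
\begin{equation*}
 (\delta_{ab}+B_{ab})V^b=D(g_{ac}\xi^c-\delta^0_aN)-\tfrac12\p_aN\,.
\end{equation*}
Taking the curl removes the last term.
\end{pr}

We solve \eqref{eq-sys} one frequency at a time. Let $\phi$ be a radial Schwartz function whose Fourier transform equals $1$ for $|\kappa|\leq1$ and $0$ for $|\kappa|\geq2$. Let $P_{\leq j}$ be the convolution in $x$ with $2^{jn}\phi(2^j\cdot)$, and set
\begin{equation*}
 P_j:=P_{\leq j}-P_{\leq j-1},\qquad S_j:=(P_{\leq j+1}-P_{\leq j-2})(-\Delta)^{-1}\cL^*,\qquad R_j:=S_j\cK\,.
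\end{equation*}
Then $S_j\cL P_j=P_j$. By scaling, the convolution kernel of $S_j$ has $L^1$-norm $C2^{-j}$, and that of $R_j$ has an $L^1$-norm $c_n$ depending only on $n$.

Let $z\in\T$. Multiplying $g$ by a positive constant changes neither $V$ nor $\Ric$, so we may assume that $z$ is a unit vector. Choose a chart with $z=(0,e_0)$ and $g(0)=\eta$. By continuity of $g$ there are balls $U'$ around $0$ and $\Xi$ around $e_0$ such that $U'\times\Xi$ is relatively compact in $\T$ and $c_n|B|\leq\frac12$ on it. If $U$ is a smaller ball around $0$, we call $U\times\Xi$ a \emph{box} around $z$.

Fix a box, and cut-off functions $\chi,\tilde\chi\in\Con_c^\infty(U',[0,1])$ with $\chi=1$ near $\overline U$ and $\tilde\chi=1$ on the support of $\chi$. The functions $\tilde V:=\chi V$, $\tilde w:=\chi w$ and $\tilde B:=\tilde\chi B$ satisfy
\begin{equation}\label{eq-sys-loc}
 \cL\tilde V+\cK(\tilde B\tilde V)=D\tilde w+\tilde\nu\quad\text{on }\R^n,\qquad \tilde\nu=\chi\nu+O(|\p\chi||\p g|)\,.
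\end{equation}
For a function $u(x,\xi)$ we put
\begin{equation*}
 \|u\|_p:=\max_{|\alpha|\leq n+2}\,\sup_{\xi\in\Xi}\|\p_\xi^\alpha u(\cdot,\xi)\|_{L^p(\R^n)},\qquad u^*(x):=\sup_{\xi\in\Xi}\big(|u|+|\p_\xi u|\big)(x,\xi)\,.
\end{equation*}
The Sobolev inequality in $\xi$ gives $\|u^*\|_{L^p}\leq C\|u\|_p$.

\begin{lem}\label{lem-dyadic}
Let $g$ be admissible. For $j\geq1$ there are smooth functions $W_j,Z_j$ on $\R^n\times\Xi$, whose Fourier transforms in $x$ are supported in $\{2^{j-2}\leq|\kappa|\leq2^{j+2}\}$, such that $P_j\tilde V=DW_j+Z_j$ and
\begin{equation*}
 \sum_j4^j\|W_j\|_2^2\leq C,\qquad \|Z_j\|_1\leq C2^{-j}\,.
\end{equation*}
If $g$ is locally Lipschitz and $\Ric\in L^\infty_\loc$, then also $\|W_j\|_\infty+\|Z_j\|_\infty\leq C2^{-j}$.
\end{lem}
\begin{pr}
Let $A_ju:=u+R_j(\tilde Bu)$. By the choice of the box, $A_j$ is inverted by the same Neumann series on every $L^p$, $1\leq p\leq\infty$, and the inverse has norm at most $2$. Since $\tilde B$ is a polynomial in $\xi$ with bounded coefficients, the $\xi$-derivatives of $A_j^{-1}$ are also bounded uniformly in $j$. Thus $\|A_j^{-1}u\|_p\leq C\|u\|_p$. Applying $S_jP_j$ to \eqref{eq-sys-loc} yields
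\begin{equation*}
 A_jP_j\tilde V=DS_jP_j\tilde w+S_jP_j\tilde\nu-R_j[P_j,\tilde B]\tilde V\,.
\end{equation*}
Define $W_j:=A_j^{-1}S_jP_j\tilde w$ and $Z_j:=P_j\tilde V-DW_j$. From $W_j=S_jP_j\tilde w-R_j(\tilde BW_j)$ we read off the Fourier supports, and smoothness follows. Moreover $\|W_j\|_2\leq C2^{-j}\|P_j\tilde w\|_2$. As $\tilde w$ is a polynomial in $\xi$ with coefficients in $L^2$, this gives the first estimate.

Since $D(A_jW_j)=A_jDW_j+R_j((D\tilde B)W_j)$, we have
\begin{equation}\label{eq-Zj}
 A_jZ_j=S_jP_j\tilde\nu-R_j[P_j,\tilde B]\tilde V+R_j\big((D\tilde B)W_j\big)\,.
\end{equation}
We claim that each term on the right has $\|\cdot\|_1$-norm at most $C2^{-j}$. For the first this holds because the coefficients of $\tilde\nu$ are finite measures. The third is bounded by $C\|\p_x\tilde B\|_2\|W_j\|_2$. For the second, let $\psi_j$ be the kernel of $P_j$. Then
\begin{equation*}
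 [P_j,\tilde B]\tilde V(x)=\int\psi_j(y)\big(\tilde B(x-y)-\tilde B(x)\big)\tilde V(x-y)\,dy\,,
\end{equation*}
which has norm at most $C\int|y||\psi_j(y)|dy\,\|\p_x\tilde B\|_2\|\tilde V\|_2\leq C2^{-j}$. This proves the claim, and with it the bound on $Z_j$.

Under the additional hypotheses $\tilde V$, $\tilde w$, $\tilde\nu$ and $\p_x\tilde B$ are bounded, and the same estimates hold with all norms replaced by $\|\cdot\|_\infty$.
\end{pr}

Summing over $j$ gives the decomposition announced in the introduction.

\begin{prop}\label{prop-dec}
Let $g$ be admissible and let $U\times\Xi$ be a box. For every $\delta\in(0,\frac13)$ there are smooth functions $W,Z$ on $U\times\Xi$ with bounded derivatives, and Borel functions $F,G,H\geq0$ on $U$, such that for all $x,y\in U$ and $\xi\in\Xi$
\begin{equation}\label{eq-dec}
\begin{aligned}
 |V-DW-Z|(x,\xi)&\leq H(x),\\
 |\p_\xi V(x,\xi)|+|\p_xW(x,\xi)|&\leq F(x),\\
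 |(W,\p_\xi W)(x,\xi)-(W,\p_\xi W)(y,\xi)|&\leq(F(x)+F(y))\,|x-y|,\\
 |Z(x,\xi)-Z(y,\xi)|&\leq(G(x)+G(y))\,|x-y|\,.
\end{aligned}
\end{equation}
Moreover, with $C$ independent of $\delta$,
\begin{equation*}
 \|F\|_{L^2(U)}\leq C,\qquad\|G\|_{L^1(U)}\leq C|\log\delta|,\qquad\|H\|_{L^1(U)}\leq C\delta\,.
\end{equation*}
\end{prop}
\begin{pr}
Choose $J$ with $2^{-J}\leq\delta<2^{1-J}$, and then $J'\geq J$ with $\|\tilde V-P_{\leq J'}\tilde V\|_2\leq\delta$. Put $Z_0:=P_{\leq0}\tilde V$ and
\begin{equation*}
 W:=\sum_{j=1}^{J'}W_j,\qquad Z:=\sum_{j=0}^JZ_j,\qquad H:=(\tilde V-P_{\leq J'}\tilde V)^*+\sum_{J<j\leq J'}Z_j^*\,.
\end{equation*}
The assertions about $H$ follow from Lemma \ref{lem-dyadic}. By the same lemma and Plancherel's theorem, $\|\p_xW\|_2\leq C$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, which is bounded on $L^2$. Every smooth function satisfies $|u(x)-u(y)|\leq C|x-y|(\mathcal M|\p u|(x)+\mathcal M|\p u|(y))$, see \cite[Appendix A]{CDL:08}. So we can take $F:=C|\Gamma|+C\mathcal M((\p_xW)^*)$.

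Finally, let $\varrho_j(x):=2^{jn}(1+2^j|x|)^{-n-1}$. Since $Z_j=P_{\leq j+2}Z_j$, we have
\begin{equation*}
 2^j|Z_j(x,\xi)|+\sup_{|y-x|\leq2^{-j}}|\p_xZ_j(y,\xi)|\leq C2^j(\varrho_j*Z_j^*)(x)=:G_j(x)\,,
\end{equation*}
and $\|G_j\|_{L^1}\leq C$. Distinguishing the cases $|x-y|\leq2^{-j}$ and $|x-y|>2^{-j}$, we see that the last inequality of \eqref{eq-dec} holds for $Z_j$ and $G_j$. Thus $G:=\sum_{j=0}^JG_j$ has the required properties.
\end{pr}

\section{Congruences}\label{sec-cong}
The functions $F$, $G$ and $H$ are only integrable, so they are controlled along curves only on average. This leads to the following notion.

\begin{defi}
A \emph{congruence} is a measurable family of Lipschitz curves $\gamma_\omega\colon[0,\tau(\omega)]\to M$, indexed by a measure space $(\Omega,\PP)$, with the following property. There are a compact set $K\subseteq\T$ and a constant $L$ such that $\PP(\Omega)\leq L$, $\tau\leq L$, the velocities lie in $K$, and
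\begin{equation}\label{eq-dens}
 \EE\int_0^\tau f(\gamma(s))\,ds\leq L\int_Mf\,d\mathrm{vol}_h
\end{equation}
for all Borel functions $f\geq0$, where $\EE$ is the integral over $\Omega$. The congruence is \emph{geodesic} if almost all of its curves are geodesics.
\end{defi}

So a congruence is a cloud of particles of bounded density in spacetime. Its curves may cross, and no bound on the density in phase space is required. Almost every curve spends zero time in any given null set, so the choice of the representative of $\Gamma$ plays no role.

If $\dot\gamma$ is an absolutely continuous curve in $TM$, we write $|\ddot\gamma|$ for its speed. For $\phi\in\Con_c^\infty(\T)$ we measure the failure of the geodesic equation by
\begin{equation*}
 e_\phi(t):=\phi(\dot\gamma(t))-\phi(\dot\gamma(0))-\int_0^tX\phi(\dot\gamma(s))\,ds\,.
\end{equation*}

\begin{defi}
A sequence of congruences with absolutely continuous velocities is \emph{asymptotically geodesic} if
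\begin{enumerate}
 \item $K$ and $L$ can be chosen independently of the index, with $\EE\int_0^\tau|\ddot\gamma|^2ds\leq L$, and
 \item $\EE\sup_{t\leq\tau}|e_\phi(t)|\to0$ along the sequence, for every $\phi\in\Con_c^\infty(\T)$.
\end{enumerate}
\end{defi}

The measure spaces may vary along the sequence. These conditions are preserved if we restrict to measurable subsets of them or to a subinterval of the parameter. By \eqref{eq-dens}, a geodesic congruence, viewed as a constant sequence, is asymptotically geodesic.
\bigskip

We first compare two individual curves. The relative velocity cannot be estimated directly, but it can be after a correction by $W$. It is essential that both terms of this correction are evaluated at the same velocity.

\begin{lem}\label{lem-path}
Let $V,W,Z$ be any functions on $U\times\Xi$ that satisfy \eqref{eq-dec}, with $V$ a polynomial in $\xi$ and $W$ smooth. Let $x,y\colon[0,\tau]\to U$ be curves with absolutely continuous velocities $\xi,\zeta\in\Xi$, and assume that
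\begin{equation*}
 e(t):=(\xi-\zeta)(t)-(\xi-\zeta)(0)+\int_0^t\big(V(x,\xi)-V(y,\zeta)\big)ds
\end{equation*}
is defined and satisfies $|e|\leq\delta$. For $\lambda>0$ set
\begin{equation*}
 v:=\xi-\zeta-e+W(x,\xi)-W(y,\xi),\qquad\Phi:=\delta+|v|+\lambda|x-y|\,.
\end{equation*}
Then, with $f:=2F(x)+2F(y)+|\dot\xi|$, we have almost everywhere
\begin{equation}\label{eq-log}
 \frac d{ds}\log\Phi\leq\lambda+f+\frac{2f^2+G(x)+G(y)}\lambda+\frac{H(x)+H(y)}\delta\,.
\end{equation}
\end{lem}
\begin{pr}
The chain rule gives
\begin{align*}
 \dot v={}&-(V-DW)(x,\xi)+(V-DW)(y,\xi)\\
 &+V(y,\zeta)-V(y,\xi)+(\xi-\zeta)\cdot\p_xW(y,\xi)\\
 &+\dot\xi\cdot\big(\p_\xi W(x,\xi)-\p_\xi W(y,\xi)\big)\,.
\end{align*}
Let $r:=|x-y|$. By \eqref{eq-dec} the three lines are bounded by $(G(x)+G(y))r+H(x)+H(y)$, by $f|\xi-\zeta|$ and by $f^2r$, respectively. Moreover $|\dot r|\leq|\xi-\zeta|\leq\delta+|v|+fr$. Hence
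\begin{equation*}
 \dot\Phi\leq(\lambda+f)(\delta+|v|)+\big(\lambda f+2f^2+G(x)+G(y)\big)r+H(x)+H(y)\,,
\end{equation*}
and we divide by $\Phi$.
\end{pr}

\begin{thm}\label{thm-comp}
Let $g$ be admissible. Let $(\alpha^k)_k$ and $(\beta^k)_k$ be asymptotically geodesic sequences, where $\alpha^k$ and $\beta^k$ have the same measure space and the same function $\tau_k$. If $d(\dot\alpha^k(0),\dot\beta^k(0))\to0$ in measure, then
\begin{equation*}
 \sup_{s\leq\tau_k}d(\dot\alpha^k(s),\dot\beta^k(s))\to0\quad\text{in measure.}
\end{equation*}
\end{thm}
\begin{pr}
Assume first that all velocities lie in one box. Fix $\delta\in(0,\frac13)$, take the functions of Proposition \ref{prop-dec}, and let $\lambda:=|\log\delta|^{1/2}\geq1$. We use the notation of Lemma \ref{lem-path} with $x=\alpha^k$ and $y=\beta^k$. Choosing test functions $\phi$ that equal the coordinates $\xi^a$ on the box, we find that $\sup|e|\to0$ in measure. Since $W$ is Lipschitz, $\Phi(0)\to\delta$ in measure. So $|e|\leq\delta$ and $\Phi(0)\leq2\delta$ outside a set whose measure tends to zero as $k\to\infty$.

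Outside this set, $\sup|x-y|\geq2\sqrt\delta$ forces $\log\Phi$ to increase by at least $\frac12\lambda^2$. On the other hand, by \eqref{eq-dens} the integral of the right-hand side of \eqref{eq-log} over $s$ and $\omega$ is at most
\begin{equation*}
 C\Big(\lambda+1+\frac{|\log\delta|}\lambda\Big)\leq C\lambda\,,
\end{equation*}
with $C$ independent of $k$ and $\delta$. Chebyshev's inequality gives
\begin{equation*}
 \limsup_{k\to\infty}\PP\big(\sup|x-y|\geq2\sqrt\delta\big)\leq C|\log\delta|^{-1/2}\,.
\end{equation*}
As $\delta$ is arbitrary, $\sup|x-y|\to0$ in measure. For every $\sigma>0$ we have
\begin{equation*}
 \sup|\xi-\zeta|\leq|\xi-\zeta|(0)+\frac2\sigma\sup|x-y|+\sqrt\sigma\,\|\dot\xi-\dot\zeta\|_{L^2}\,,
\end{equation*}
as one sees by comparing $(\xi-\zeta)(t)$ with its initial value if $t\leq\sigma$, and with its mean over $[t-\sigma,t]$ otherwise. So $\sup|\xi-\zeta|\to0$ in measure too.

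In general, cover the compact set $K$ containing all velocities by finitely many boxes. Choose $\ell>0$ such that every ball of radius $3\ell$ centered in $K$ lies in one of them. Given $\Lambda>0$, discard those $\omega$ with $\int(|\ddot\alpha^k|^2+|\ddot\beta^k|^2)ds>\Lambda$, a set of measure at most $C/\Lambda$. The remaining velocities move by at most $\ell$ on intervals of length $s_0:=\ell^2/\Lambda$. Suppose that the assertion holds for them up to the parameter $ms_0$. Then we may restrict to those $\omega$ with $\tau_k>ms_0$ for which the two velocities at $ms_0$ have distance less than $\ell$. We split this set into finitely many pieces, on each of which both velocities stay in one box for a further time $s_0$. By the first part, the assertion holds up to $(m+1)s_0$. Finitely many steps exhaust $[0,L]$, and then we let $\Lambda\to\infty$.
\end{pr}

For constant sequences this is a uniqueness statement.

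\begin{cor}\label{cor-uniq}
Let $g$ be admissible, and let $\alpha,\beta$ be geodesic congruences with the same $(\Omega,\PP)$ and $\tau$. If $\dot\alpha_\omega(0)=\dot\beta_\omega(0)$ for almost every $\omega$, then $\alpha_\omega=\beta_\omega$ for almost every $\omega$.
\end{cor}

\section{The geodesic flow}\label{sec-flow}
Let $(g_k)_k$ approximate $g$. We denote the geodesics, the spray and the Liouville measure of $g_k$ by $\gamma^k_z$, $X_k$ and $\mu_k$, and write $\varphi^k_sz:=\dot\gamma_z^k(s)$. The flow $\varphi^k$ preserves $\mu_k$, and $d\mu_k/d\mu\to1$ locally uniformly. Hence for compact $K\subseteq\T$ and Borel $f\geq0$
\begin{equation}\label{eq-liou}
 \int_{\{z\in K:\ \varphi^k_sz\in K\}}f(\varphi_s^kz)\,d\mu(z)\leq C\int_Kf\,d\mu\,,
\end{equation}
with $C$ independent of $k$, $s$ and $f$. Although $\Gamma_k$ converges only weakly, its oscillations average out along most geodesics. The proof is a Lagrangian form of the averaging argument of \cite{GLPS:88, DL:89b}.

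\begin{lem}\label{lem-av}
Let $K\subseteq\T$ be compact. Let $\tau_k\colon K\to[0,\infty)$ be measurable and uniformly bounded, with $\varphi^k_sz\in K$ for $0\leq s\leq\tau_k(z)$. Then the curves $\gamma_z^k|_{[0,\tau_k(z)]}$, indexed by $(K,\mu)$, form an asymptotically geodesic sequence for $g$.
\end{lem}
\begin{pr}
The uniform bounds follow from \eqref{eq-liou}. We may assume that $\phi$ is supported over a chart. Then $e_\phi(t)=\int_0^t(X_k-X)\phi(\varphi^k_sz)\,ds$, and $(X_k-X)\phi$ is a finite sum of terms $a_k(x)\psi(x,\xi)$. Here $\psi$ is a fixed test function, and the $a_k$ are supported in a fixed compact set and tend to zero weakly in $L^2(\R^n)$. In particular $\eps_k:=\|a_k\|_{H^{-1}}\to0$. By \eqref{eq-liou} we may change $a_k$ by $1/k$ in $L^2$, so we can assume it to be smooth.

For $\theta\in(0,1)$ define $u(x,\xi)$ by its Fourier transform in $x$,
\begin{equation*}
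 \hat u(\kappa,\xi):=\frac{\hat a_k(\kappa)}{i\xi\cdot\kappa+\theta\langle\kappa\rangle},\qquad\langle\kappa\rangle:=(1+|\kappa|^2)^{1/2}\,,
\end{equation*}
and let $b:=a_k-Du$. We use $L^2$-norms over $x\in\R^n$ and $\xi$ in a fixed large ball. Then $u$ and $\p_\xi u$ have norm at most $C\theta^{-2}\eps_k$. For $|\kappa|\geq1$ we have
\begin{equation*}
 \int\frac{\theta^2\langle\kappa\rangle^2}{(\xi\cdot\kappa)^2+\theta^2\langle\kappa\rangle^2}\,d\xi\leq C\theta\,,
\end{equation*}
so $b$ has norm at most $C\sqrt\theta+C\eps_k$. Now
\begin{equation*}
 a_k\psi=X_k(u\psi)+\big(b\psi-uX_k\psi+\psi\,\Gamma_k(\xi,\xi)\cdot\p_\xi u\big)\,.
\end{equation*}
Since $\Gamma_k$ is bounded in $L^2_\loc$, both $u\psi$ and the bracket have $L^1$-norm at most $C\sqrt\theta+C\theta^{-2}\eps_k$. We integrate along $\varphi^k$ from $0$ to $t$ and use \eqref{eq-liou}. Letting first $k\to\infty$ and then $\theta\to0$, we obtain $\EE\int_0^{\tau_k}|e_\phi|\,dt\to0$. Finally, $\EE\|\dot e_\phi\|_{L^2}^2$ is bounded by \eqref{eq-liou}, and $e_\phi(0)=0$ gives
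\begin{equation*}
 \sup|e_\phi|\leq\sigma^{-1}\|e_\phi\|_{L^1}+\sqrt\sigma\,\|\dot e_\phi\|_{L^2}
\end{equation*}
for every $\sigma>0$. Thus $\EE\sup|e_\phi|\to0$.
\end{pr}

The next definition is modeled on the maximal regular flows of \cite{ACF:15}. It does not refer to any approximation of $g$.

\begin{defi}\label{def-flow}
A \emph{timelike geodesic flow} assigns, measurably, to almost every $z\in\T$ an open interval $I_z\ni0$ and a timelike geodesic $\gamma_z\colon I_z\to M$ with $\dot\gamma_z(0)=z$, such that:
\begin{enumerate}
 \item\label{it-max} Towards a finite end of $I_z$, the velocity $\dot\gamma_z$ eventually stays outside every compact subset of $\T$.
 \item\label{it-cong} For every compact $K\subseteq\T$, every $L>0$ and either sign, the curves $s\mapsto\gamma_z(\pm s)$, stopped at $s=L$ or when $\dot\gamma_z$ leaves $K$, form a congruence indexed by $(K,\mu)$.
\end{enumerate}
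We write $\varphi_sz:=\dot\gamma_z(s)$ and $\T_s:=\{z:s\in I_z\}$.
\end{defi}

We can now prove our main result.

\begin{thm}\label{thm-flow}
Let $g\in\Con^0\cap W^{1,2}_\loc$ be a Lorentzian metric whose Ricci curvature is a measure. Then $g$ has a timelike geodesic flow, which is unique up to a null set of initial velocities. Moreover:
\begin{enumerate}
 \item For almost every $z$, the function $g(\dot\gamma_z,\dot\gamma_z)$ is constant.
 \item\label{it-group} For every $s$ and almost every $z\in\T_s$ we have $I_{\varphi_sz}=I_z-s$ and $\gamma_{\varphi_sz}=\gamma_z(s+\cdot)$.
 \item The map $\varphi_s\colon\T_s\to\T_{-s}$ preserves the Liouville measure.
 \item\label{it-stab} The geodesic flows of any sequence $(g_k)_k$ approximating $g$ converge to $\varphi$ in measure. That is, every subsequence has a further subsequence along which, for almost every $z\in\T$ and every compact interval $I\subseteq I_z$, the geodesics $\gamma_z^k$ are eventually defined on $I$ and converge to $\gamma_z$ in $\Con^1(I)$.
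\end{enumerate}
\end{thm}
\begin{pr}
Let $(K_R)_{R\in\N}$ be an exhaustion of $\T$ by compact sets with $K_R\subseteq K_{R+1}^\circ$, and let $\ell_R>0$ be the distance from $K_R$ to $TM\setminus K_{R+1}^\circ$.

\emph{Uniqueness.} By Corollary \ref{cor-uniq}, two flows agree for almost every $z\in K_R$ as long as $|s|\leq R$ and neither has left $K_R$. Since $R$ is arbitrary, they agree on the intersection of their intervals. These intervals coincide by Definition \ref{def-flow},\ref{it-max}.

\emph{Construction.} Let $(g_k)_k$ be any approximating sequence. For $z\in K_R$ let $\tau^k_R(z)$ be the largest $t\leq R$ such that $\varphi^k_sz\in K_R$ for all $s\in[0,t]$, and set
\begin{equation*}
 d_R^{k,l}(z):=\sup\{d(\varphi^k_sz,\varphi^l_sz):0\leq s\leq\min(\tau_R^k(z),\tau_R^l(z))\}\,.
\end{equation*}
By Lemma \ref{lem-av} and Theorem \ref{thm-comp}, $d_R^{k,l}\to0$ in measure on $K_R$ as $k,l\to\infty$. After passing to a subsequence, we have for all $R$ and almost every $z\in K_R$
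\begin{equation}\label{eq-good}
 \sum_kd_R^{k,k+1}(z)<\infty,\qquad\liminf_{k\to\infty}\int_{\{s\in[0,R]:\ \varphi^k_sz\in K_R\}}|\ddot\gamma^k_z|^2ds<\infty\,.
\end{equation}
The second property follows from \eqref{eq-liou} and Fatou's lemma. For such $z$ let
\begin{equation*}
 T(z):=\sup_R\,\limsup_{k\to\infty}\tau^k_R(z)\,.
\end{equation*}
If $t<T(z)$, there are $R$ and $k$ with $\tau_R^k(z)\geq t$ and $\sum_{l\geq k}d^{l,l+1}_{R+1}(z)<\ell_R$. By induction on $l\geq k$, the curve $\varphi^l_sz$ cannot reach the boundary of $K_{R+1}$ for $s\leq t$. So these curves converge uniformly on $[0,t]$. This defines a continuous curve $s\mapsto\varphi_sz$ in $\T$ on $[0,T(z))$. It is the velocity of its projection $\gamma_z$, and $g(\dot\gamma_z,\dot\gamma_z)$ is constant, because the same is true for $\gamma_z^k$ and $g_k$.

Suppose that $s=0$ or $0<s<T(z)$, and that $z,\varphi_sz\in K_R^\circ$ with $s\leq R$. Then $\varphi_s^kz\in K_R$ for large $k$. By \eqref{eq-good} for $R+1$ and the Cauchy--Schwarz inequality, there is $c=c(z,R)>0$ such that infinitely many of these curves stay in $K_{R+1}$ during $[s,s+c]$. Hence $T(z)\geq s+c$. This shows that $T(z)>0$. Since $c$ does not depend on $s$, it also gives Definition \ref{def-flow},\ref{it-max}. For negative parameters we set $\gamma_z(-s):=\gamma_{-z}(s)$.

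For non-negative $f\in\Con_c(\T)$, Fatou's lemma and the invariance of $\mu_k$ yield
\begin{equation}\label{eq-sub}
 \int_{\T_s}f\circ\varphi_s\,d\mu\leq\liminf_{k\to\infty}\int f\,d\mu_k=\int f\,d\mu\,.
\end{equation}
So $(\varphi_s)_*(\mu|_{\T_s})\leq\mu$, which implies Definition \ref{def-flow},\ref{it-cong}.

\emph{The geodesic equation.} Fix $0<t<R$, and let $S$ be the set of $z\in\T_t$ with $\varphi_sz\in K_R^\circ$ for all $s\in[0,t]$. For $z\in S$ we eventually have $\tau_R^k(z)\geq t$. If $f$ is continuous on $K_R$, then
\begin{equation*}
 \int_0^tf(\varphi^k_sz)\,ds\to\int_0^tf(\varphi_sz)\,ds\quad\text{in measure on }S\,.
\end{equation*}
By \eqref{eq-liou} and \eqref{eq-sub} this extends to all $f\in L^1(K_R)$. Taking $f=X\phi$ and using Lemma \ref{lem-av}, we get $e_\phi(t)=0$ along $\gamma_z$ for almost every $z\in S$. We apply this to all $R$, all rational $t$ and countably many $\phi$ that locally provide the coordinates $\xi^a$. It follows that almost every $\gamma_z$ is a geodesic.

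We have constructed a timelike geodesic flow from a subsequence of an arbitrary approximating sequence. Together with uniqueness, this proves assertion \ref{it-stab}.

\emph{The flow property.} Fix $s$. By \eqref{eq-sub}, the families $\gamma_{\varphi_sz}$ and $\gamma_z(s+\cdot)$ are defined for almost every $z\in\T_s$, and they become geodesic congruences when stopped as in the proof of uniqueness. They have the same initial velocities, so that proof gives assertion \ref{it-group}. In particular $\varphi_s$ and $\varphi_{-s}$ are inverse to each other almost everywhere. Both satisfy \eqref{eq-sub}, hence they preserve $\mu$.
\end{pr}

No curvature condition is imposed on the $g_k$ in assertion \ref{it-stab}. If they do satisfy an energy condition, then by Lemma \ref{lem-ec} nothing has to be assumed about the curvature of the limit.

\begin{cor}
Let $(g_k)_k$ be smooth metrics satisfying the strong or the weak energy condition. Assume that they are bounded in $W^{1,2}_\loc$ and converge locally uniformly to a Lorentzian metric $g$. Then $g$ has a unique timelike geodesic flow, and the flows of the $g_k$ converge to it in measure.
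\end{cor}

This applies to the high-frequency limits of Burnett (\cite{Bur:89}) and of Green and Wald (\cite{GW:11}). There $\Gamma_k-\Gamma$ stays of order one and produces an effective energy-momentum tensor, yet typical test particles follow the geodesics of the limit metric.

\begin{rem}
The exceptional null set cannot be avoided. The Lipschitz metric $-(1-|x|)dt^2+dx^2$ on $\{|x|<1\}$ is admissible. A particle at rest at $x=0$ can leave to either side, along the solutions of $\dot t=(1-|x|)^{-1}$, $\dot x^2=|x|/(1-|x|)$.
\end{rem}

\begin{rem}\label{rem-blue}
Theorem \ref{thm-flow} does not exclude that $\gamma_z$ ends at a point of $M$ with unbounded velocity. If $g$ is locally Lipschitz, this does not happen. Indeed, a causal curve with an endpoint has finite $h$-length near it, and $|\ddot\gamma|\leq C|\dot\gamma|^2$ in a chart then bounds $\log|\dot\gamma|$ from both sides. So in this case almost every $\gamma_z$ is an inextendible causal curve and meets every Cauchy hypersurface.
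\end{rem}

\section{Maximal curves}\label{sec-max}
In this section $(M,g)$ is time-oriented. A causal curve is \emph{maximal} if no causal curve with the same endpoints is longer. If $(M,g)$ is globally hyperbolic, then any two causally related points are joined by a maximal curve (\cite[Proposition 6.4]{Sae:16}). We now relate these curves to geodesics.

\begin{prop}\label{prop-max}
Every congruence of maximal curves parametrized by proper time is geodesic. If $g$ is admissible, such congruences do not branch: if $\alpha$ and $\beta$ are two of them with the same $(\Omega,\PP)$ and $\tau$, and $\alpha_\omega=\beta_\omega$ near $s=0$ for all $\omega$, then $\alpha_\omega=\beta_\omega$ for almost every $\omega$.
\end{prop}
\begin{pr}
We work in countably many charts. By the one-dimensional maximal theorem, the supremum over small $t\neq0$ of $|g(x+te_a)-g(x)|/|t|$ is locally square-integrable. By \eqref{eq-dens}, it is integrable along almost every curve $\gamma$ of the congruence. For the same reason the partial derivatives of $g$ exist, and equal the weak ones, at $\gamma(s)$ for almost every $s$. Applying \eqref{eq-dens} to $|\p g_k-\p g|$, where $g_k$ are mollifications of $g$, we also see that for almost every curve $g\circ\gamma$ is absolutely continuous and obeys the chain rule.

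Let $\gamma$ have these properties and let $\phi$ be a test function of $s$. The curves $\gamma+\eps\phi e_a$ are uniformly timelike for small $\eps$. By dominated convergence their length is differentiable at $\eps=0$, and maximality gives
\begin{equation*}
 \int\Big(g_{ab}\dot\gamma^b\dot\phi+\tfrac12\p_ag_{bc}\dot\gamma^b\dot\gamma^c\phi\Big)ds=0\,.
\end{equation*}
So $g_{ab}\dot\gamma^b$, and hence $\dot\gamma$, is absolutely continuous, and the chain rule turns this identity into the geodesic equation. The second assertion now follows from Corollary \ref{cor-uniq}.
\end{pr}

For Lipschitz metrics with bounded Ricci curvature we can treat individual curves. Since $\Gamma$ is still defined only almost everywhere, we use the variational form of the geodesic equation.

\begin{defi}
Let $g$ be locally Lipschitz. A timelike curve $\gamma$ of class $\Con^{1,1}_\loc$ is \emph{critical} if the energy $\frac12\int g(\dot\gamma,\dot\gamma)ds$ has derivative zero at $\eps=0$ under all variations $\gamma+\eps\phi$ in a chart, where $\phi\in\Con^{1,1}$ has compact support.
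\end{defi}

The energy is locally Lipschitz with respect to the $\Con^1$-norm, so this does not depend on the chart. For $g\in\Con^1$ the critical curves are precisely the classical timelike geodesics.

\begin{thm}\label{thm-lip}
Let $g$ be locally Lipschitz with $\Ric\in L^\infty_\loc$.
\begin{enumerate}
 \item Every $z\in\T$ is the initial velocity of a unique maximally extended critical curve. For almost every $z$ this curve is $\gamma_z$.
 \item Every maximal curve of positive length is critical when parametrized by proper time. In particular, such curves never branch.
\end{enumerate}
\end{thm}
\begin{pr}
We work in a box and set $V_J:=P_{\leq J}\tilde V$. These are smooth, uniformly bounded quadratic forms in $\xi$. Let $\gamma$ be any $\Con^{1,1}$-curve with velocity in the box, defined on an interval of length at most one. By Lemma \ref{lem-dyadic},
\begin{equation*}
 P_j\tilde V(\gamma,\dot\gamma)=\frac d{ds}W_j(\gamma,\dot\gamma)-\ddot\gamma\cdot\p_\xi W_j(\gamma,\dot\gamma)+Z_j(\gamma,\dot\gamma)\,,
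\end{equation*}
where $W_j$, $\p_\xi W_j$ and $Z_j$ are $O(2^{-j})$. Hence for Lipschitz functions $\psi$ and $J'\geq J$
\begin{equation}\label{eq-trace}
 \Big|\int_0^t\psi\,(V_{J'}-V_J)(\gamma,\dot\gamma)\,ds\Big|\leq C2^{-J}(1+\|\ddot\gamma\|_{L^\infty})\|\psi\|_{\Con^{0,1}}\,.
\end{equation}
So $V_J(\gamma,\dot\gamma)$ has a weak-$*$ limit $V_\gamma\in L^\infty$.

Let $g_J:=P_{\leq J}(\chi g)$. Since $g$ and $g^{-1}$ are Lipschitz and $\chi=1$ near $\overline U$, we have $g_J=g+O(2^{-J})$ and $\Gamma[g_J](\xi,\xi)=V_J+O(2^{-J})$ on the box. For $\gamma_\eps:=\gamma+\eps\phi$, the derivative of the $g_J$-energy with respect to $\eps$ is
\begin{equation*}
 -\int g_J\big(\phi,\ddot\gamma_\eps+\Gamma[g_J](\dot\gamma_\eps,\dot\gamma_\eps)\big)ds\,.
\end{equation*}
By \eqref{eq-trace} it converges as $J\to\infty$, uniformly for small $\eps$. So the $g$-energy is differentiable in $\eps$, with derivative $-\int g(\phi,\ddot\gamma+V_\gamma)ds$ at $0$. Thus $\gamma$ is critical if and only if $\ddot\gamma=-V_\gamma$. By \eqref{eq-trace} this is equivalent to
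\begin{equation}\label{eq-crit}
 \Big|\dot\gamma(t)-\dot\gamma(0)+\int_0^tV_J(\gamma,\dot\gamma)\,ds\Big|\leq C2^{-J}\quad\text{for all $t$ and $J$.}
\end{equation}

The solutions of $\ddot\gamma=-V_{J'}(\gamma,\dot\gamma)$ with initial velocity $z$ exist on a common interval and have uniformly bounded acceleration. By \eqref{eq-trace} they satisfy \eqref{eq-crit} for $J\leq J'$. A subsequence converges in $\Con^1$, and its limit is critical.

Given two critical curves with initial velocity $z$, we apply Lemma \ref{lem-path} to $V_J=DW+Z$, where $W:=\sum_{j=1}^JW_j$ and $Z:=\sum_{j=0}^JZ_j$. By Lemma \ref{lem-dyadic} and Bernstein's inequality, \eqref{eq-dec} holds with $F=G=CJ$ and $H=0$. By \eqref{eq-crit} we can take $\delta=C2^{-J}$. With $\lambda=J$ we obtain
\begin{equation*}
 \Phi(t)\leq C2^{-J}e^{CJt}\,.
\end{equation*}
For $Ct<\log2$ this tends to zero as $J\to\infty$, so the curves agree for such $t$. The same argument applies backwards. Hence the set of parameters where two critical curves have the same velocity is open and closed, and uniqueness follows.

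Since $V_J\to V$ in $L^2$, the bound \eqref{eq-dens} shows that $V_\gamma=V(\gamma,\dot\gamma)$ along almost every curve of a congruence. So almost every $\gamma_z$ is critical, and it is maximally extended by Definition \ref{def-flow},\ref{it-max}.

Finally, by \cite{LLS:21} a maximal curve $\gamma$ of positive length for a Lipschitz metric is timelike, and it is of class $\Con^{1,1}$ when parametrized by proper time. For a variation as above let $\sigma:=(-g(\dot\gamma_\eps,\dot\gamma_\eps))^{1/2}=1+O(\eps)$. Then $\sigma=\frac12(1+\sigma^2)+O(\eps^2)$. So the length is differentiable at $\eps=0$, and its derivative is the negative of that of the energy. It vanishes by maximality.
\end{pr}

Combined with the existence of maximal curves, this restores the classical picture.

\begin{cor}
Let $(M,g)$ be globally hyperbolic, with $g$ locally Lipschitz and $\Ric\in L^\infty_\loc$. Then at every point $x$ the critical curves define an exponential map on a set of future directed timelike vectors. Every point of $I^+(x)$ is reached by a critical curve from $x$ that is maximal.
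\end{cor}

\section{Inextendibility}\label{sec-ext}
To show that a singular spacetime has no rough extension, one has to control all possible coordinates near its boundary. For weak null singularities, Sbierski (\cite{Sbi:24}) excluded Lipschitz extensions, and Cameron and Sbierski (\cite{CS:26}) excluded extensions of class $\Con^0\cap W^{1,p}_\loc$, $p>1$, within spherical symmetry. The preprint \cite{OAI:26} treats $p=2$ for generic data near a Kerr solution. Here we give a criterion for $p>2$ that assumes nothing about the structure of the singularity. Like the conditions of Clarke and Kr\'olak (\cite{CK:85}), it involves only integrals of the curvature along single geodesics.

In this section $(M,g)$ is smooth and globally hyperbolic with $\Ric=\Lambda g$, $\Lambda\in\R$. A \emph{$W^{1,p}$-extension} is a smooth isometric embedding of $M$ as a proper open subset of a connected manifold with a Lorentzian metric of class $\Con^0\cap W^{1,p}_\loc$, again denoted by $g$. No field equation is imposed on it. Its \emph{future boundary} $\p^+M$ consists of the points of $\p M$ at which some smooth timelike curve of the extension arrives from within $M$, where it is future directed.

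We use the following description of $\p^+M$ (\cite[Section 2]{Sbi:18}, see also \cite{GaL:17}). For $q\in\p^+M$ and $\eps>0$ there is a chart $(x^0,x')\in(-\eps_0,\eps_0)\times(-\eps_1,\eps_1)^{n-1}$ centered at $q$, with $|g-\eta|<\eps$, and a Lipschitz function $f$ such that $\{x^0<f(x')\}\subseteq M$, $\p_0$ is future directed on this set, and the graph of $f$ lies in $\p^+M$ and is achronal in the chart.

Fix $p\in(2,\infty)$ and such a chart, with $\eps\leq\frac1{20}$ sufficiently small depending on $n$ and $p$. Then $f$ is $2$-Lipschitz. For small $r$ and $\delta\ll r$ set
\begin{equation*}
 \rho:=f(x')-x^0,\qquad O:=\{|x'|<r,\ 0<\rho<\delta\},\qquad\Xi:=\{|\xi-e_0|<2\eps\}\,.
\end{equation*}

\begin{lem}\label{lem-exit}
For small $\delta$ there is a set $\mathcal G$ of positive measure of vectors whose geodesics $\gamma\colon[0,T)\to M$ satisfy $T\leq2\delta$, $\dot\gamma\in O\times\Xi$ and $\frac12(T-s)\leq\rho(\gamma(s))\leq2(T-s)$.
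\end{lem}
\begin{pr}
The set $A$ of $(x,\xi)$ with $x\in O$, $|x'|<r/2$ and $|\xi-e_0|<\eps$ has measure at least $c\delta$, with $c>0$ independent of $\delta$. For $z\in A$ let $[0,T)$ be the largest interval on which $\dot\gamma_z\in O\times\Xi$. On it $-2\leq\dot\rho\leq-\frac12$, so $T\leq2\delta$ and $|x'|\leq\frac34r$. By the invariance of $\mu$,
\begin{equation*}
 \int_A\int_0^T|\Gamma(\gamma_z)|\,ds\,d\mu\leq C\delta\int_O|\Gamma|\,dx=o(\delta)\,.
\end{equation*}
So for small $\delta$ the velocity changes by less than $\eps/2$ for half of the $z\in A$. For these, the interval can end only because $\rho\to0$.
\end{pr}

\begin{lem}\label{lem-bdry}
On $O\times\Xi$ we have $\p_xV=DY+Q+\rho^{-1}Q'$, where $Y$ is smooth, $Y,\p_\xi Y,Q'\in L^p(O\times\Xi)$ and $Q\in L^{p/2}(O\times\Xi)$.
\end{lem}
\begin{pr}
Take a Whitney cover of $O$ by balls $U_i$ of radius $r_i$. Thus the doubled balls $2U_i$ have bounded overlap and lie in a relatively compact part of the chart, and $\rho$ is comparable to $r_i$ on $2U_i$. Let $(\psi_i)_i$ be a subordinate partition of unity on $O$ with $|\p\psi_i|\leq C/r_i$. Put $m_i:=(1+|\p g|)1_{2U_i}$ and $a_i:=\|m_i\|_{L^p}$, so that $\sum_ia_i^p<\infty$.

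Fix $i$ and consider \eqref{eq-sys-loc}, with $\chi=1$ on $U_i$ and both cut-off functions supported in $2U_i$ with gradients at most $C/r_i$. By the product rule,
\begin{equation*}
 \cL\tilde V+\mathbf B\,\p_x\tilde V=D\tilde w+\nu',\qquad|\nu'|\leq C(m_i^2+m_i/r_i)\,,
\end{equation*}
where the matrix $\mathbf B$ is linear in $\tilde B$. Hence $|\mathbf B|\leq C\eps$ and $|D\mathbf B|\leq C(m_i+1/r_i)$. The operator $\Sigma:=\p_x(-\Delta)^{-1}\cL^*$ satisfies $\Sigma\cL=\p_x$. By the Calder\'on--Zygmund theorem it is bounded on $L^p$ and on $L^{p/2}$; this is where we need $p>2$. For small $\eps$ the operator $A:=1+\Sigma\mathbf B$ is therefore invertible on both spaces.

Let $Y_i:=A^{-1}\Sigma\tilde w$. It is smooth, as one sees by differentiating $AY_i=\Sigma\tilde w$, because $\mathbf B$ and $\tilde w$ are smooth with compact support in $x$. As in \eqref{eq-Zj},
\begin{equation*}
 \p_x\tilde V-DY_i=A^{-1}\Sigma\big(\nu'+(D\mathbf B)Y_i\big)=Q_i+r_i^{-1}Q_i'\,,
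\end{equation*}
where, uniformly in $\xi$, the $L^p$-norms of $Y_i$, $\p_\xi Y_i$ and $Q_i'$ are at most $Ca_i$, and $\|Q_i\|_{L^{p/2}}\leq Ca_i^2$. The lemma follows with $Y:=\sum\psi_iY_i$, $Q:=\sum\psi_iQ_i$ and $Q':=\rho\sum(r_i^{-1}\psi_iQ_i'-(D\psi_i)Y_i)$.
\end{pr}

For a timelike geodesic $\gamma$ let $\mathcal R(s)$ be the matrix of the tidal operator $R(\cdot,\dot\gamma)\dot\gamma$ in a parallel frame. Jacobi fields are measured in this frame too.

\begin{thm}\label{thm-ext}
Let $(M,g)$ be smooth and globally hyperbolic with $\Ric=\Lambda g$, and let $2<p<\infty$. Suppose that $q$ is a future boundary point of a $W^{1,p}$-extension. Then for every neighborhood of $q$ there is a set of positive measure of future directed timelike vectors whose geodesics $\gamma\colon[0,T)\to M$, $T<\infty$, end on $\p^+M$ in this neighborhood and satisfy
\begin{equation}\label{eq-tidal}
 \int_0^T\Big|\int_0^t\mathcal R(s)\,ds\Big|^pdt<\infty\,.
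\end{equation}
Along these geodesics every Jacobi field $J$ has $\dot J\in L^p(0,T)$.

In particular, if along almost every future incomplete timelike geodesic some Jacobi field has $\int|\dot J|^2ds=\infty$, then there is no $W^{1,p}$-extension with $\p^+M\neq\emptyset$, for any $p>2$.
\end{thm}
\begin{pr}
By the invariance of $\mu$, a function in $L^1(O\times\Xi)$ is integrable along almost every geodesic of $\mathcal G$. Fix one along which $|\Gamma|^p$, $|Y|^p$, $|\p_\xi Y|^p$, $|Q'|^p$ and $|Q|$ are integrable. In coordinates the tidal operator is
\begin{equation*}
 \p_cV^a-D(\Gamma^a_{cb}\xi^b)+O(|\Gamma|^2)\,,
\end{equation*}
and along the geodesic $D=\frac d{ds}+V\cdot\p_\xi$. By Lemmas \ref{lem-exit} and \ref{lem-bdry} it therefore has the form
\begin{equation*}
 \dot y+q_1+\frac{q_2}{T-s},\qquad y,q_2\in L^p(0,T),\quad q_1\in L^1(0,T)\,.
\end{equation*}
The coordinate matrix of a parallel frame and its inverse are in $W^{1,p}(0,T)$, since $\Gamma\in L^p$ along $\gamma$. So $\mathcal R$ has the same form. Hardy's inequality now gives $b(t):=\int_0^t\mathcal R\,ds\in L^p(0,T)$, which is \eqref{eq-tidal}.

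With $N:=\dot J+bJ$ the Jacobi equation $\ddot J=-\mathcal RJ$ becomes $\dot J=N-bJ$, $\dot N=bN-b^2J$. This system has integrable coefficients, so $J$ and $N$ are bounded and $\dot J\in L^p$.
\end{pr}

The criterion also detects singularities across which the metric extends continuously. Consider a region with coordinates $(u,v,\theta)$, where $u$ and $v$ are bounded and increase to the future, in which
\begin{equation*}
 g=-4\Omega^2du\,dv+\sigma_{AB}(d\theta^A-b^Adv)(d\theta^B-b^Bdv)\,.
\end{equation*}

\begin{prop}
Assume that $\Omega^{\pm1}$, $\sigma^{\pm1}$ and $b$ are bounded, together with their first and second derivatives with respect to $y=(u,\theta)$. If all Jacobi fields along a timelike geodesic $\gamma$ in this region have $\dot J\in L^p$, then $\p_v\sigma\in L^p$ along $\gamma$.
\end{prop}
\begin{pr}
Let $\pi=(\pi_u,\pi_\theta)$ be the momenta conjugate to $y$. Unit speed geodesics, parametrized by $v$, are the solutions of Hamilton's equations for
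\begin{equation*}
 b\cdot\pi_\theta-\Omega^2\,\frac{1+|\pi_\theta|_\sigma^2}{\pi_u}\,.
\end{equation*}
These give $u'=\Omega^2(1+|\pi_\theta|^2_\sigma)/\pi_u^2$ and $|\pi'|\leq C|\pi_u|(1+u')$. As $u$ and $v$ are bounded, so are $\log|\pi_u|$ and $\pi_\theta$, and $v$ is comparable to proper time. The linearized system thus has bounded coefficients. Its solutions $(\delta y,\delta\pi)$ are Lipschitz, and its fundamental matrix has a bounded inverse. The part $J$ of $\delta y$ orthogonal to $\dot\gamma$ is a Jacobi field, with
\begin{equation*}
 g(J,J)=\sigma(\delta\theta,\delta\theta)+(\pi\cdot\delta y)^2\,.
\end{equation*}
The derivative of this function is $\p_v\sigma(\delta\theta,\delta\theta)+O(1)$, and it is in $L^p$ by assumption. The claim follows by polarization.
\end{pr}

So if almost all future incomplete timelike geodesics end in such regions and $\p_v\sigma\notin L^p$ along them, then no other choice of coordinates yields a $W^{1,p}$-extension to the future.

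\section{Conclusion}
We have seen that weak solutions of the Einstein equations determine the motion of almost all massive test particles. A metric in $\Con^0\cap W^{1,2}_\loc$ whose Ricci curvature is a measure has a unique timelike geodesic flow. This flow preserves the Liouville measure and does not depend on how the metric is approximated. Hence timelike completeness has an intrinsic meaning, almost everywhere, for all such metrics that satisfy the strong energy condition.

Three questions remain open. First, our method does not reach null geodesics, because the ellipticity used in Section \ref{sec-force} degenerates on the light cone. Second, we do not know whether an energy condition excludes the blow-up of velocities described in Remark \ref{rem-blue}. Third, in contrast to Theorem \ref{thm-flow}, we have not proved Theorem \ref{thm-ext} at the endpoint $p=2$. If it holds there, then Christodoulou's form of strong cosmic censorship in vacuum would follow from a statement about geodesic deviation.

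\end{document}
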